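\documentclass[11pt]{amsart}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\F{{\mathbf F}}
\def\Qab{{\mathbf Q}^{\mathrm{ab}}}
\def\g{{\mathfrak g}}
\def\RR{{\mathcal R}}
\def\BB{{\mathcal B}}
\def\Kl{\mathrm{Kl}}
\def\Tr{\mathrm{Tr}}
\def\Gal{\mathrm{Gal}}
\def\Lie{\mathrm{Lie}}
\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}
\def\ord{\mathrm{ord}}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Kloosterman sums, eigenvalues and irreducibility]
{The Frobenius eigenvalues of Kloosterman sums in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix an integer $n\ge 2$. The Kloosterman sums in $n$ variables attached to a nonzero element $a$ of a finite field of characteristic $p$ are governed by $n$ Frobenius eigenvalues. We show that if $p$ is large in terms of $n$ and of the degree of $a$ over $\F_p$, then these eigenvalues satisfy no multiplicative relations other than those imposed by duality and by the determinant. For odd $n$ it follows that their characteristic polynomial is irreducible over the maximal abelian extension of $\Q$, unless $a$ and $-a$ are conjugate. In particular, for odd $n$ and all but finitely many $p$ this polynomial is irreducible for every nonzero $a\in\F_p$.
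\end{abstract}

\maketitle

\section{Introduction}

Let $\bar\Q\subset\C$ be the field of algebraic numbers and $\Qab\subset\bar\Q$ the maximal abelian extension of $\Q$. Let $p$ be an odd prime and $\zeta\in\bar\Q$ a root of unity of order $p$. We choose an embedding $\bar\Q\subset\bar\Q_p$ and denote by $v$ the valuation on $\bar\Q_p$ with $v(p)=1$. Let $\F_q$ be a field with $q=p^f$ elements. The {\sl degree} of $a\in\F_q$ is $\deg(a)=[\F_p(a):\F_p]$, and {\sl conjugate} elements of $\F_q$ are those conjugate over $\F_p$.

Let $n\ge2$ be an integer, and put
$$h=[n/2],\qquad \eps=(-1)^n.$$
For $a\in\F_q^*$ consider the Kloosterman sum
$$\Kl_n(a,\F_q)=\sum_{\substack{x_1,\dots,x_n\in\F_q\\ x_1\cdots x_n=a}}
\zeta^{\Tr_{\F_q/\F_p}(x_1+\cdots+x_n)}.$$
By a theorem of Deligne (\cite[\S7]{Deligne}, \cite[theorem~4.1.1]{KatzGKM}), there are algebraic integers $\alpha_0(a),\dots,\alpha_{n-1}(a)$, all of whose Galois conjugates have absolute value $q^{(n-1)/2}$, such that
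$$(-1)^{n-1}\Kl_n(a,\F_{q^m})=\alpha_0(a)^m+\cdots+\alpha_{n-1}(a)^m
\quad\text{for all } m\ge1.$$
They are the eigenvalues of Frobenius on the stalk at $a$ of the Kloosterman sheaf. We number them in order of nondecreasing valuation and put
$$P_a(T)=\prod_{i=0}^{n-1}(T-\alpha_i(a))\in\Z[\zeta][T].$$
Complex conjugation takes $\Kl_n(a,\F_{q^m})$ to $\Kl_n(\eps a,\F_{q^m})$, and therefore
\begin{equation}
\label{dual}
\alpha_i(\eps a)\,\alpha_{n-1-i}(a)=q^{n-1}.
\end{equation}

There are two basic questions about the polynomial $P_a$: whether it is irreducible, and which multiplicative relations hold between its roots. Our answer to the first one is as follows.

\begin{thm}
\label{irred}
Let $n\ge3$ be odd and let $r\ge1$. For all but finitely many primes $p$ the following holds. Let $\F_q$ have characteristic $p$ and let $a\in\F_q^*$ have degree at most $r$. Then $P_a(T)$ is irreducible over $\Qab$ if and only if $a$ and $-a$ are not conjugate.

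In particular, for all but finitely many $p$ the polynomial $P_a(T)$ is irreducible over $\Q(\zeta)$ for every $a\in\F_p^*$.
\end{thm}

The second question is answered for both parities of $n$, and for several points at once. Let us call nonzero algebraic numbers $\beta_1,\dots,\beta_u$ {\sl independent modulo} $\Qab$ if $\beta_1^{m_1}\cdots\beta_u^{m_u}\in\Qab$ with $m_i\in\Z$ forces all $m_i$ to vanish.

\begin{thm}
\label{indep}
Let $n\ge2$ and $r\ge1$. There is a number $p_0(n,r)$ with the following property. Let $\F_q$ have characteristic $p>p_0(n,r)$, and let $a_1,\dots,a_u\in\F_q^*$ be pairwise nonconjugate elements with $\deg(a_1)+\cdots+\deg(a_u)\le r$. Then the $hu$ numbers
$$\alpha_i(a_\nu),\qquad 0\le i<h,\quad 1\le\nu\le u,$$
are independent modulo $\Qab$.
\end{thm}

Call $a\in\F_q^*$ {\sl regular} if the following numbers are independent modulo $\Qab$: the $\alpha_i(a)$ with $i<h$ when $n$ is even, and the $\alpha_i(a)$ with $i\ne h$ when $n$ is odd. Call $a$ {\sl symmetric} if $n$ is odd and $a$ is conjugate to $-a$. Without a bound on the degree we have the following estimate.

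\begin{thm}
\label{density}
For all integers $n\ge2$ and $A\ge1$ there is a constant $c(n,A)$ such that, in every finite field $\F_q$ of odd characteristic $p$, at most $c(n,A)\,q/p^A$ nonzero elements are neither regular nor symmetric.
\end{thm}

\begin{rem}
The known approach to both questions is statistical and relies on monodromy modulo auxiliary primes. In this way Chavdarov \cite{Chavdarov} proved generic irreducibility of the numerators of zeta functions in families of curves, and Kowalski \cite{Kowalski} proved generic independence of their roots. The closest earlier work is that of Perret-Gentil \cite{PG}, who obtained independence results for the $\alpha_i(a)$ for almost all $a\in\F_q^*$ when $q$ is a high power of $p$. That method does not reach prime fields, because the coefficient field $\Q(\zeta)$ grows with $p$. As far as we know, both questions were open over $\F_p$ for general $n$, even for almost all $a$.

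Our method is $p$-adic. The $p$-adic theory of these sums and its link with the equation $(z\,d/dz)^ny=zy$ are due to Dwork \cite{Dwork} and Sperber \cite{Sperber1,Sperber2}. Expansions in powers of $\zeta-1$ were used by Wan \cite{Wan} to distinguish Kloosterman sums and to find their degrees; see also Fisher \cite{Fisher}. We combine such expansions for all the eigenvalues with Katz's computation \cite{KatzDG} of a differential Galois group.
\end{rem}

\begin{exs}
\label{intro}
The following statements are verified in Section \ref{prf}.
\begin{enumerate}
\item If $n=3$ and $p\ge11$, or if $n=4$ and $p\ge13$, then every $a\in\F_p^*$ is regular.
\item Let $n$ be odd and $q=p$. For all but finitely many $p$, each $\alpha_i(a)$ has degree exactly $n(p-1)/\gcd(n,p-1)$ over $\Q$.
\end{enumerate}
\end{exs}

\begin{rem}
One has $\alpha_0(a)\cdots\alpha_{n-1}(a)=q^{n(n-1)/2}$ \cite[\S7]{Deligne}. For odd $p$, the geometric monodromy group of the Kloosterman sheaf is $\SL_n$ if $n$ is odd and $\Sp_n$ if $n$ is even \cite[theorem~11.1]{KatzGKM}. Since $\sqrt q\in\Qab$, Kronecker's approximation theorem shows that for regular $a$ the powers of the diagonal matrix with entries $\alpha_i(a)/q^{(n-1)/2}$ are dense in a maximal torus of the compact form of this group. In this sense the eigenvalues at a regular point are as independent as possible.
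\end{rem}

\begin{rem}
Two things are not proved here. First, we give no closed formula for $p_0(n,r)$. Second, we do not decide whether $P_a$ is irreducible for even $n\ge4$. For even $n$ and regular $a$ we only see, by looking at constant terms, that the set of roots of any factor of $P_a$ over $\Qab$ is stable under $\alpha\mapsto q^{n-1}/\alpha$.
\end{rem}

In Section \ref{diff} we introduce entire functions $W_1,\dots,W_{n-1}$ and determine the linear relations between the logarithms of their dilates. In Section \ref{gamma} we express the eigenvalues $\alpha_i(a)$, up to a small $p$-adic error, in terms of the $W_j$. The three theorems are proved in Section \ref{prf}.

\section{A differential equation and its Wronskians}
\label{diff}

This section takes place over $\C$. Rows and columns of $n\times n$ matrices are indexed by $0,\dots,n-1$. We write $\Delta_j(M)$ for the determinant of the upper left $j\times j$ block of $M$, and $\theta=z\,d/dz$. Put
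$$[t]_0=1,\qquad [t]_k=(t+1)(t+2)\cdots(t+k),$$
and define power series $y_{ij}(z)\in\Q[[z]]$ by expanding in powers of $t$:
\begin{equation}
\label{defY}
f_j(z,t):=\sum_{k\ge0}\frac{(t+k)^j}{[t]_k^{\,n}}\,z^k=\sum_{i\ge0}y_{ij}(z)\,t^i .
\end{equation}
The matrix $Y(z)=(y_{ij}(z))_{0\le i,j<n}$ satisfies $Y(0)=1$. For $1\le j\le n$ put
$$W_j(z)=\Delta_j(Y(z)),\qquad \log W_j(z)=\sum_{k\ge1}c_{j,k}\,z^k .$$
Thus $W_1(z)=\sum_k z^k/k!^n$.

\begin{rem}
\label{entire}
The coefficients of $z^k$ in $y_{ij}$, in $W_j$ and in $\log W_j$ lie in $\Z[1/k!]$. Cauchy's estimate on the circle $|t|=1/2$ bounds the coefficient of $z^k$ in $y_{ij}$ by $2^{i+nk}(k+1)^j/k!^n$. Hence the $y_{ij}$ and the $W_j$ are entire functions of order at most $1/n<1$. By Hadamard's theorem,
$$W_j(z)=\prod_\rho(1-z/\rho),$$
where $\rho$ runs over the zeros of $W_j$ with multiplicities.
\end{rem}

Let $N$ be the matrix with entries $1$ in the positions $(i+1,i)$ and $0$ elsewhere. Let $C(z)$ be obtained from $N$ by putting $z$ in the position $(0,n-1)$. Let $J$ be the matrix with entries $(-1)^i$ in the positions $(i,n-1-i)$ and $0$ elsewhere; it is alternating for even $n$. We put $G=\SL_n$ if $n$ is odd, and we let $G$ be the symplectic group of $J$ if $n$ is even. In both cases $G$ is connected and its Lie algebra $\g$ is simple.

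\begin{lem}
\label{ode}
\begin{enumerate}
\item[(i)] $\theta Y=YC(z)-NY$.
\item[(ii)] $Y(z)\in G$ for all $z$, and $N\in\g$.
\item[(iii)] $W_j(z)=W_{n-j}(\eps z)$ for $1\le j\le n-1$.
\end{enumerate}
\end{lem}

{\sl Proof.} From (\ref{defY}) we get $(\theta+t)f_j=f_{j+1}$ and $f_n=t^n+zf_0$. Reducing modulo $t^n$ gives (i). Since $C(z)$ and $N$ have trace zero, $\det Y$ is constant, so $\det Y=1$.

Equation (i) has only one power series solution with constant term $1$, because $M\mapsto kM+NM-MN$ is invertible for each $k\ge1$. A direct check gives
$$N^{\top}J+JN=0,\qquad C(\eps z)^{\top}J+JC(z)=0.$$
It follows that $J^{-1}(Y(\eps z)^{\top})^{-1}J$ is also such a solution. Therefore
$$Y(z)=J^{-1}(Y(\eps z)^{\top})^{-1}J .$$
For even $n$ this says that $Y^{\top}JY=J$, which completes the proof of (ii). For any $n$ it shows that $W_j(z)$ is the lower right $j\times j$ minor of $Y(\eps z)^{-1}$. By Jacobi's formula for complementary minors, that minor is $W_{n-j}(\eps z)$. \qed

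\smallskip

Fix a branch of $\log z$ on a slit plane, and for $\mu\in\C^*$ put
$$Z_\mu(z)=\exp(N\log z)\,Y(\mu z).$$
Then $Z_\mu$ takes values in $G$ and $\theta Z_\mu=Z_\mu C(\mu z)$. The first column of $Z_\mu$ is therefore a basis of solutions of
\begin{equation}
\label{bessel}
\theta^ny=\mu zy,
\end{equation}
and the other columns are its successive derivatives. Since $\exp(N\log z)$ is lower unitriangular, $\Delta_j(Z_\mu)=W_j(\mu z)$.

\begin{thm}[Katz]
\label{katz}
The differential Galois group of (\ref{bessel}) over $\C(z)$ is $\SL_n$ for odd $n$ and $\Sp_n$ for even $n$.
\end{thm}

{\sl Proof.} See \cite{KatzDG}, and also \cite[\S6]{FG}. \qed

\smallskip

The next statement is a standard application of the Goursat--Kolchin--Ribet argument \cite[\S1.8]{KatzESDE}; compare \cite{BBH}.

\begin{prop}
\label{product}
Let $\mu_1,\dots,\mu_s\in\C^*$, and assume that $\mu_\nu/\mu_{\nu'}\notin\{1,\eps\}$ for $\nu\ne\nu'$. Then $(Z_{\mu_1},\dots,Z_{\mu_s})$ is a generic point of $G^s$ over $\C(z)$.
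\end{prop}

{\sl Proof.} The entries of the $Z_{\mu_\nu}$ generate a Picard--Vessiot extension of $\C(z)$. Its differential Galois group $H$ is a closed subgroup of $G^s$, and its transcendence degree is $\dim H$ \cite[chapter~1]{PS}. As $G^s$ is connected, it suffices to prove that $\Lie(H)=\g^s$.

By Theorem \ref{katz}, $\Lie(H)$ projects onto each factor. Suppose that $\Lie(H)\ne\g^s$. Since $\g$ is simple, the lemmas of Goursat and Ribet show that the projection of $\Lie(H)$ to some pair of factors, with parameters $\mu$ and $\mu'$ say, is the graph of an automorphism of $\g$. This graph is stable under $H$. Hence the differential modules attached to the adjoint representation for $\mu$ and for $\mu'$ are isomorphic. In particular, they have the same exponential factors at $\infty$ \cite[chapter~3]{PS}.

The exponential factors of (\ref{bessel}) at $\infty$ are $\exp(n\omega(\mu z)^{1/n})$ with $\omega^n=1$. The adjoint representation is the symmetric square for even $n$, and consists of the endomorphisms of trace zero for odd $n$. So its exponential factors are the $\exp(n\kappa z^{1/n})$ with
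$$\kappa=(\omega+\eps\omega')\mu^{1/n},\qquad \omega^n=\omega'^{\,n}=1 .$$
Consider the set of the $n$th powers of those $\kappa$ whose absolute value is maximal. For even $n$ it is $\{2^n\mu\}$. For odd $n$ the maximum is attained exactly when $\omega'/\omega=\eta^{\pm1}$, where $\eta$ is an $n$th root of unity nearest to $-1$. Since $(1-\eta^{-1})^n=-(1-\eta)^n$, the set is then $\{\pm(1-\eta)^n\mu\}$. In both cases $\mu'/\mu\in\{1,\eps\}$, contrary to the hypothesis. \qed

\begin{thm}
\label{logs}
Let $\lambda_1,\dots,\lambda_s$ be distinct nonzero complex numbers. Then no nontrivial $\C$-linear combination of the $hs$ power series
$$\log W_j(\lambda_\nu z),\qquad 1\le j\le h,\quad 1\le\nu\le s,$$
is a polynomial. In particular, these series are linearly independent.
\end{thm}

{\sl Proof.} We first show that the functions $W_j(\lambda_\nu z)$ are multiplicatively independent. Let $\mu$ run over representatives of the classes of the $\lambda_\nu$ modulo $\{1,\eps\}$. Let $e$ be the rank of $G$, so that $e=n-1$ for odd $n$ and $e=h$ for even $n$. By Lemma \ref{ode}(iii), our functions are members, with distinct indices, of the family $\Delta_j(Z_\mu)$, $1\le j\le e$. By Proposition \ref{product}, a multiplicative relation between the latter holds identically on a power of $G$. But $\Delta_1,\dots,\Delta_e$ restrict to independent characters of the diagonal torus of $G$. So the relation is trivial.

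Now suppose that $\sum b_{j\nu}\log W_j(\lambda_\nu z)$ is a polynomial, where the $b_{j\nu}\in\C$ are not all zero. Differentiating gives an identity between meromorphic functions on $\C$. Taking residues, we obtain
$$\sum_{j,\nu}b_{j\nu}\,\ord_{z=\rho}W_j(\lambda_\nu z)=0\quad\text{for all }\rho\in\C .$$
This linear system has integer coefficients, so it also has a nonzero integer solution $(m_{j\nu})$. The product formula of Remark \ref{entire} then gives $\prod W_j(\lambda_\nu z)^{m_{j\nu}}=1$, a contradiction. \qed

\begin{cor}
\label{modp}
For each $r\ge1$ there are positive integers $K=K(n,r)$ and $D=D(n,r)$, with $K!$ dividing $D$, that have the following property. Let $F$ be a field in which $D\ne0$, and let $\lambda_1,\dots,\lambda_s$ be distinct elements of $F^*$ with $s\le r$. Then the $hs$ vectors
$$(c_{j,k}\lambda_\nu^k)_{1\le k\le K}\in F^K,\qquad 1\le j\le h,\quad1\le\nu\le s,$$
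are linearly independent.
\end{cor}

{\sl Proof.} It suffices to treat one value of $s$. Regard the $\lambda_\nu$ as indeterminates. Let $R$ be the ring obtained from $\Q[\lambda_1,\dots,\lambda_s]$ by inverting all $\lambda_\nu$ and all $\lambda_\nu-\lambda_{\nu'}$ with $\nu\ne\nu'$. Consider the matrix $(c_{j,k}\lambda_\nu^k)$ over $R$, with rows indexed by $k\ge1$ and columns by $(j,\nu)$. By Theorem \ref{logs}, its minors of size $hs$ have no common zero at a complex point of $\mathrm{Spec}\,R$. By the Nullstellensatz, $1$ is an $R$-linear combination of finitely many of them. Let $K$ bound the indices of the rows involved, and let $D$ be a multiple of $K!$ that clears the rational denominators in this identity. The identity can then be specialized to $F$, and shows that one of the minors is nonzero. \qed

\section{Kloosterman sums and the $p$-adic gamma function}
\label{gamma}

In this section $p\ge n+3$. Let $\pi\in\Q_p(\zeta)$ be the uniformizer with
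$$\pi^{p-1}=-p,\qquad \zeta\equiv1+\pi\bmod\pi^2 .$$
Congruences are taken in the ring of integers of $\bar\Q_p$. We write $\hat a$ for the Teichm\"uller lift of $a$.

Morita's function $\Gamma_p\colon\Z_p\to\Z_p^*$ is the continuous function whose value at a positive integer $m$ is $(-1)^m\prod_{0<j<m,\ p\nmid j}j$. It satisfies $\Gamma_p(y+1)=-y\Gamma_p(y)$ for $y\in\Z_p^*$. For $Q=p^d$ and $0\le k<Q-1$, the Gross--Koblitz formula \cite{GK} reads
\begin{equation}
\label{GK}
g(k):=-\sum_{y\in\F_Q^*}\hat y^{-k}\zeta^{\Tr_{\F_Q/\F_p}(y)}
=\pi^{\sigma(k)}\prod_{l=1}^{d}\Gamma_p\Big(\Big\langle\frac{p^lk}{Q-1}\Big\rangle\Big).
\end{equation}
Here $\sigma(k)$ is the sum of the digits of $k$ in base $p$, and $\langle\cdot\rangle$ is the fractional part. Fourier inversion on $\F_Q^*$ gives
\begin{equation}
\label{mellin}
(-1)^{n-1}\Kl_n(a,\F_Q)=\frac1{1-Q}\sum_{k=0}^{Q-2}g(k)^n\,\hat a^k .
\end{equation}

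We are going to interpret (\ref{mellin}) as a trace. Let $\BB$ be the Banach algebra of power series $\sum g_is^i$ over $\Q_p(\pi,\mu_{q-1})$ with $g_i\to0$. The series with
$$v(g_i)\ge\min(i,n)\quad\text{for all } i$$
form a closed subring $\RR\subset\BB$.

\begin{lem}
\label{analytic}
The function $s\mapsto\Gamma_p(ps)$ on $\Z_p$ is given by an element of $\RR$ with constant term $1$.
\end{lem}

{\sl Proof.} This is a weak form of a known estimate, and we include the argument. For a positive integer $s$,
$$\Gamma_p(ps)=\prod_{m=0}^{s-1}u(m),\qquad u(m)=-\prod_{j=1}^{p-1}(pm+j)\equiv1\bmod p .$$
We have $\log u(m)=\sum_{k\ge0}b_km^k$, where $b_0\in p\Z_p$ and
$$b_k=\frac{(-1)^{k-1}p^k}{k}\sum_{j=1}^{p-1}j^{-k}\qquad(k\ge1).$$
Let $S_k(s)$ be the polynomial of degree $k+1$, without constant term, that interpolates $\sum_{m=0}^{s-1}m^k$.

If $0\le k\le p-2$, then $v(b_k)\ge k+1$, and $S_k\in\Z_p[s]$ by the von Staudt--Clausen theorem. If $k\ge p-1$, the same theorem shows that all coefficients of $b_kS_k$ have valuation at least
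$$k-v(k)-1-v(k+1)\ge k-1-\frac{\log(k+1)}{\log p}\ge p-3\ge n,$$
and the middle expression tends to infinity with $k$. Hence $X=\sum_kb_kS_k$ lies in $\RR$, has no constant term, and has all its coefficients divisible by $p$.

For $m<p$ we have $X^m/m!\in\RR$. For $m\ge p$ the coefficients of $X^m/m!$ have valuation at least $m-(m-1)/(p-1)\ge p-1\ge n$. So $\exp X$ converges in $\RR$. It agrees with $\Gamma_p(ps)$ at the positive integers, and by continuity on all of $\Z_p$. \qed

\smallskip

For a root of unity $x\in\mu_{q-1}$ define an operator $L_x$ on $\BB$ by
$$(L_x\varphi)(s)=\sum_{k=0}^{p-1}(\pi^nx)^k\,\Gamma_p(-ps-k)^n\,\varphi(ps+k).$$
This makes sense because the functional equation gives
\begin{equation}
\label{shift}
\Gamma_p(-ps-k)=\Gamma_p(-ps)/[ps]_k\in\RR\qquad(0\le k\le p-1).
\end{equation}
The operators $\varphi(s)\mapsto\varphi(ps+k)$ are completely continuous, and so is $L_x$. Given $a\in\F_q^*$, put
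$$\Phi=L_{x^{p^{f-1}}}\cdots L_{x^p}L_x,\qquad x=\hat a .$$
By \cite{Serre}, traces and Fredholm determinants of completely continuous operators may be computed in any orthonormal basis, and
$$\det(1-T\Phi)=\sum_{j\ge0}(-1)^jE_jT^j=\exp\Big(-\sum_{m\ge1}\Tr(\Phi^m)\frac{T^m}m\Big),$$
where $E_j$ is the sum of the principal $j\times j$ minors of the matrix of $\Phi$.

\begin{lem}
\label{fredholm}
$\displaystyle\det(1-T\Phi)=\prod_{i=0}^{n-1}(1-\alpha_i(a)T)\prod_{i\ge n}(1-q^iT).$
\end{lem}

{\sl Proof.} Let $m\ge1$ and $Q=q^m=p^d$. Since $x^q=x$, we have $\Phi^m=L_{x^{p^{d-1}}}\cdots L_x$. For $0\le k\le Q-1$ write $k=k_1p^{d-1}+\cdots+k_d$ in base $p$, and put $s_0=s$, $s_l=ps_{l-1}+k_l$. Expanding the product, we see that $\Phi^m$ is the sum over $k$ of the operators
$$\varphi(s)\mapsto w_k(s)\,\varphi(Qs+k),\qquad
w_k(s)=\pi^{n\sigma(k)}x^k\prod_{l=1}^d\Gamma_p(-s_l)^n .$$
The map $s\mapsto Qs+k$ fixes $s^*=k/(1-Q)\in\Z_p$. In the orthonormal basis $(s-s^*)^j$ the $k$th operator is triangular, with diagonal entries $w_k(s^*)Q^j$. So its trace is $w_k(s^*)/(1-Q)$.

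If $k<Q-1$ and $s=s^*$, then $-s_l=\langle p^lk/(Q-1)\rangle$. Thus $w_k(s^*)=g(k)^nx^k$ by (\ref{GK}). If $k=Q-1$ and $s=s^*$, then $-s_l=1$ for all $l$. As $\Gamma_p(1)=-1$, we get $w_k(s^*)=Q^n$. By (\ref{mellin}),
$$\Tr(\Phi^m)=\sum_{i=0}^{n-1}\alpha_i(a)^m+\frac{Q^n}{1-Q}
=\sum_{i=0}^{n-1}\alpha_i(a)^m+\sum_{i\ge n}q^{im},$$
and the lemma follows. \qed

\smallskip

Write $W_{j,K}$ for the Taylor polynomial of $W_j$ of degree $K$. Part (i) of the next theorem is due to Sperber \cite{Sperber2}. Part (ii) is the kind of congruence that underlies the theory of \cite{Dwork,Sperber1}; we prove it directly in the form that we need.

\begin{thm}
\label{congr}
Let $K\ge1$ satisfy $n(K+1)\le p-1$, and let $a\in\F_q^*$.
\begin{enumerate}
\item[(i)] For all $i$ we have $\alpha_i(a)\in\Q_p(\pi)$ and $v(\alpha_i(a))=if$.
\item[(ii)] For $1\le j\le n$,
$$\frac{\alpha_0(a)\cdots\alpha_{j-1}(a)}{q^{j(j-1)/2}}\equiv
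\prod_{l=0}^{f-1}W_{j,K}\big(\pi^n\hat a^{p^l}\big)\bmod\pi^{n(K+1)} .$$
\end{enumerate}
\end{thm}

{\sl Proof.} We use the basis $1,s,s^2,\dots$ of $\BB$. By (\ref{shift}),
$$L_x(s^j)=\Gamma_p(-ps)^n\sum_{k=0}^{p-1}\frac{(ps+k)^j}{[ps]_k^{\,n}}\,(\pi^nx)^k .$$
This series lies in $\RR$. So the $i$th row of the matrix of $L_x$ is divisible by $p^{\min(i,n)}$. Let $1\le j\le n$ and $I_0=\{0,\dots,j-1\}$. Every $j\times j$ minor of $L_x$ is then divisible by $p^{j(j-1)/2}$. It is divisible by $p^{1+j(j-1)/2}$ if its set of rows is not $I_0$.

Compare the last display with (\ref{defY}). The matrix of $L_x$ is a product of three matrices. The first is the lower unitriangular matrix of multiplication by $\Gamma_p(-ps)^n$. The second is diagonal, with entries $p^i$. The third consists of the Taylor polynomials of degree $p-1$ of the $y_{ij}$, evaluated at $\pi^nx$. These polynomials have coefficients in $\Z_p$ by Remark \ref{entire}. Therefore
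$$p^{-j(j-1)/2}\Delta_j(L_x)\equiv W_{j,K}(\pi^nx)\bmod\pi^{n(K+1)} .$$

By the Cauchy--Binet formula, $E_j$ is a sum of products of $f$ minors, one from each factor of $\Phi$. The sum is indexed by $f$-tuples of $j$-element sets, and these sets are the row sets of the $f$ minors. The tuple $(I_0,\dots,I_0)$ contributes the product of the $\Delta_j(L_{x^{p^l}})$. Every other term is divisible by $p\,q^{j(j-1)/2}$. Since $\pi^{n(K+1)}$ divides $p$, we obtain
\begin{equation}
\label{Ej}
q^{-j(j-1)/2}E_j\equiv\prod_{l=0}^{f-1}W_{j,K}\big(\pi^n\hat a^{p^l}\big)\bmod\pi^{n(K+1)} .
\end{equation}
In particular, $v(E_j)=fj(j-1)/2$.

Let $e_j$ be the $j$th elementary symmetric function of the $\alpha_i(a)$. By Lemma \ref{fredholm},
$$E_j=e_j+\sum_{m=1}^je_{j-m}\tau_m\quad\text{with } v(\tau_m)\ge mnf .$$
For $1\le m\le j\le n$ we have $\binom{j-m}2+mn\ge\binom j2+1$. By induction on $j$ it follows that $e_j/E_j\equiv1\bmod p$, and so $v(e_j)=fj(j-1)/2$. The Newton polygon of $P_a$ now shows that $v(\alpha_i(a))=if$. Since these valuations are distinct and $P_a$ has coefficients in $\Q_p(\pi)$, each root lies in $\Q_p(\pi)$. This proves (i). It also gives $\alpha_0(a)\cdots\alpha_{j-1}(a)/e_j\equiv1\bmod p$, and (ii) follows from (\ref{Ej}). \qed

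\smallskip

From now on $\log$ denotes the $p$-adic logarithm on $\bar\Q_p^*$ with $\log p=0$. It is a homomorphism that commutes with $\Gal(\bar\Q_p/\Q_p)$.

\begin{cor}
\label{logcongr}
Under the assumptions of Theorem \ref{congr},
$$\log\big(\alpha_0(a)\cdots\alpha_{j-1}(a)\big)\equiv
\sum_{k=1}^Kc_{j,k}\,\pi^{nk}\sum_{l=0}^{f-1}\hat a^{kp^l}\bmod\pi^{n(K+1)} .$$
\end{cor}

{\sl Proof.} Both sides of Theorem \ref{congr}(ii) are congruent to $1$ modulo $\pi^2$, and $\log$ is an isometry on such elements. It remains to expand
$$\log W_{j,K}(z)=\sum_{m\ge1}(-1)^{m-1}\frac{(W_{j,K}(z)-1)^m}m$$
at a point $z$ divisible by $\pi^n$. The terms with $m\le K$ add up to a polynomial in $\Z_p[z]$ that is congruent to $\sum_{k\le K}c_{j,k}z^k$ modulo $z^{K+1}$. The terms with $K<m<p$ are divisible by $\pi^{n(K+1)}$. For $m\ge p$ we have $nm-(p-1)v(m)\ge m\ge p$, so these terms are divisible by $\pi^p$. \qed

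\section{Frobenius eigenvalues and their relations}
\label{prf}

We begin with a familiar consequence of Kronecker's theorem on roots of unity.

\begin{lem}
\label{kron}
Let $\gamma$ be a product of integer powers of numbers $\alpha_i(a)$ with $a\in\F_q^*$. If $\gamma\in\Qab$, then $\log\gamma\in\Q_p$.
\end{lem}

{\sl Proof.} By (\ref{dual}), $\gamma$ is a unit outside $p$. All its Galois conjugates have the same complex absolute value. Let $\tau\in\Gal(\bar\Q_p/\Q_p)$. The restriction of $\tau$ to $\Q(\gamma)$ fixes one prime above $p$. Since $\Q(\gamma)/\Q$ is abelian, it fixes all of them. Thus $\tau(\gamma)/\gamma$ is a unit whose conjugates all have absolute value $1$, hence a root of unity. So $\tau(\log\gamma)=\log\gamma$. \qed

\smallskip

For $a\in\F_q^*$ and $k\ge1$ put
$$t_k(a)=\sum_{l=0}^{\deg(a)-1}a^{kp^l}\in\F_p .$$

\begin{prop}
\label{key}
Let $p>2n$ and $a_1,\dots,a_u\in\F_q^*$. Suppose that the numbers $\alpha_i(a_\nu)$ with $0\le i<h$ and $1\le\nu\le u$ are not independent modulo $\Qab$. Then there are elements $b_{j\nu}\in\F_p$, not all zero, such that
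\begin{equation}
\label{linear}
\sum_{j=1}^h\sum_{\nu=1}^ub_{j\nu}\,c_{j,k}\,t_k(a_\nu)=0
\end{equation}
for every $k\ge1$ with $n(k+1)\le p-1$.
\end{prop}

{\sl Proof.} Let $K$ be the largest such $k$. Let $d_\nu=\deg(a_\nu)$, and let $\beta_{i\nu}$ be the eigenvalues attached to $a_\nu$ over the field $\F_p(a_\nu)$. Then $\alpha_i(a_\nu)=\beta_{i\nu}^{f/d_\nu}$. Put
$$\ell_{j\nu}=\log(\beta_{0\nu}\cdots\beta_{j-1,\nu}),\qquad1\le j\le h .$$
The hypothesis and Lemma \ref{kron} give integers $m_{j\nu}$, not all zero, such that
$$\ell:=\sum_{j,\nu}m_{j\nu}\ell_{j\nu}\in\Q_p .$$
Dividing by a power of $p$, we may assume that some $m_{j\nu}$ is prime to $p$. Corollary \ref{logcongr}, applied over each field $\F_p(a_\nu)$, gives
$$\ell\equiv\sum_{k=1}^Kr_k\pi^{nk}\bmod\pi^{n(K+1)},\qquad
r_k=\sum_{j,\nu}m_{j\nu}c_{j,k}\sum_{l=0}^{d_\nu-1}\hat a_\nu^{kp^l}\in\Z_p .$$
In particular, $v(\ell)>0$. Since $\ell\in\Q_p$, it lies in $p\Z_p$. Hence
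$$\sum_{k=1}^Kr_k\pi^{nk}\equiv0\bmod\pi^{n(K+1)} .$$
Suppose that some $r_k$ is a unit, and take the least such $k$. The earlier terms are divisible by $p$, and the later ones by $\pi^{n(k+1)}$. So the sum has the same valuation as $\pi^{nk}$, which is impossible. Thus all $r_k$ lie in $p\Z_p$, and we may take $b_{j\nu}=m_{j\nu}\bmod p$. \qed

\smallskip

{\bf Proof of Theorem \ref{indep}.} Take $K$ and $D$ from Corollary \ref{modp}, and put
$$p_0(n,r)=\max\big(D,\ n(K+1)\big).$$
Suppose that $p>p_0(n,r)$ and that the conclusion fails. Then (\ref{linear}) holds for $1\le k\le K$. The conjugates of $a_1,\dots,a_u$ are distinct nonzero elements of $\F_q$, and there are at most $r$ of them. So (\ref{linear}) is a nontrivial linear relation between the vectors $(c_{j,k}\lambda^k)_{1\le k\le K}$, where $1\le j\le h$ and $\lambda$ runs over these conjugates. This contradicts Corollary \ref{modp}. \qed

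\begin{rem}
\label{reg}
Let $n$ be odd. By (\ref{dual}), $a$ is regular if and only if the $2h$ numbers $\alpha_i(a)$, $\alpha_i(-a)$ with $i<h$ are independent modulo $\Qab$. Hence, for either parity of $n$, Theorem \ref{indep} implies that every nonsymmetric $a\in\F_q^*$ of degree at most $r$ is regular when $p>p_0(n,2r)$.
\end{rem}

{\bf Proof of Theorem \ref{irred}.} Let $p>p_0(n,2r)$. By Theorem \ref{congr}(i), the roots of $P_a$ have distinct valuations. If $a$ and $-a$ are conjugate, then $P_a=P_{-a}$, and (\ref{dual}) gives $\alpha_h(a)^2=q^{2h}$. So $P_a$ has a rational root.

Otherwise $a$ is regular, by Remark \ref{reg}. Suppose that $P_a$ is a product of two monic nonconstant polynomials over $\Qab$. One of them does not vanish at $\alpha_h(a)$. Up to sign, its constant term is a nonempty product of distinct $\alpha_i(a)$ with $i\ne h$. This product lies in $\Qab$, contrary to regularity. \qed

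\smallskip

{\bf Proof of Theorem \ref{density}.} Consider the rational matrix $M=(c_{j,k}\lambda^k)$, with rows indexed by $k\ge1$ and columns by the pairs $(j,\lambda)$ with $1\le j\le h$ and $\lambda\in\{1,\eps\}$. By Theorem \ref{logs}, its columns remain linearly independent after finitely many rows are deleted. So we can choose $A$ disjoint finite sets $S_1,\dots,S_A$ of row indices, on each of which the columns are linearly independent. Let $K$ be the largest index used.

For all $p$ larger than a bound depending only on $n$ and $A$, the independence on each $S_i$ persists modulo $p$, and also $n(K+1)\le p-1$ and $p>p_0(n,4A)$. The remaining primes are taken care of by enlarging $c(n,A)$. If $q<p^{2A}$, then there are no exceptional elements, by Remark \ref{reg}. Assume therefore that $q\ge p^{2A}$.

Let $a\in\F_q^*$ be an element that is not regular. Apply Proposition \ref{key} to the elements $\lambda a$ with $\lambda\in\{1,\eps\}$. Since $t_k(\lambda a)=\lambda^kt_k(a)$, we obtain a nonzero vector $b$ over $\F_p$ with
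$$(Mb)_k\,t_k(a)=0\quad\text{for } 1\le k\le K .$$
Each $S_i$ contains an index $k_i$ with $(Mb)_{k_i}\ne0$. Hence $t_{k_i}(a)=0$, and so
$$\Tr_{\F_q/\F_p}(a^{k_i})=0\qquad(1\le i\le A).$$
There are at most $K^A$ choices for $(k_1,\dots,k_A)$. Fix one of them. The $k_i$ are distinct and less than $p$. By Weil's bound \cite{Weil}, the additive character sum over $\F_q$ of any nontrivial $\F_p$-linear combination of the monomials $X^{k_i}$ has absolute value at most $K\sqrt q$. So the $A$ equations have at most
$$q/p^A+K\sqrt q\le(K+1)\,q/p^A$$
solutions, and the theorem follows. \qed

\smallskip

It remains to check Examples \ref{intro}.

\begin{ex}
Let $n=3$, $p\ge11$ and $a\in\F_p^*$. Here $\log W_1=z-\frac38z^2+\cdots$. For $a_1=a$, $a_2=-a$ and $k=1,2$, the equations (\ref{linear}) read
$$(b_{11}-b_{12})\,a=0,\qquad -\tfrac38(b_{11}+b_{12})\,a^2=0 .$$
They have no nonzero solution, so $a$ is regular.

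Let $n=4$, $p\ge13$ and $a\in\F_p^*$. From (\ref{defY}) we find $W_1=1+z+\frac1{16}z^2+\cdots$ and $W_2=1-2z+\frac38z^2+\cdots$. Thus
$$\log W_1=z-\tfrac7{16}z^2+\cdots,\qquad\log W_2=-2z-\tfrac{13}8z^2+\cdots .$$
The determinant of $(c_{j,k})_{1\le j,k\le2}$ is $-5/2$. By Proposition \ref{key}, $a$ is regular.
\end{ex}

\begin{ex}
Let $n$ be odd, $q=p>p_0(n,2)$ and $a\in\F_p^*$. The automorphism $\zeta\mapsto\zeta^c$ takes $P_a$ to $P_{c^na}$. By Theorem \ref{congr} with $K=1$,
$$\alpha_0(b)\equiv1+\pi^n\hat b\bmod\pi^{2n}\qquad(b\in\F_p^*),$$
so the polynomials $P_b$ are pairwise distinct. They are irreducible over $\Q(\zeta)$ by Theorem \ref{irred}. Hence the minimal polynomial of $\alpha_i(a)$ over $\Q$ is the product of the $P_b$ with $b\in a\,(\F_p^*)^n$. Its degree is $n(p-1)/\gcd(n,p-1)$.
\end{ex}

\end{document}
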